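\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\tEE}{\widetilde{\mathbb{E}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\SOS}{\mathsf{SOS}}
\newcommand{\Cov}{\mathsf{Cov}}

\title{The integrality gap of sum-of-squares on the hypercube\\ at every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Grigoriev (2001) and Laurent (2003) proved that the sum-of-squares relaxation of maximizing a quadratic form over $\{\pm1\}^n$ is not exact at any even degree below $n$. The gap in their example vanishes as $n$ grows, so it leaves open how well the hierarchy \emph{approximates}. We determine the worst-case integrality ratio at every degree $2r$, for forms with zero diagonal. For $r\le n/4$ it is $\Theta(\log(n/r))$. For $2r=(1-\eps)n$ with $0<\eps\le1/2$ it is $1+\Theta(\eps^2+1/n)$, up to a factor $\log^2(2/\eps)$ in the excess over $1$.

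In particular, degree $n^{0.99}$ improves on the basic semidefinite relaxation by only a constant factor, and Max-Cut has a constant integrality gap at degree $0.99n$. The bound at high degrees replaces the parity obstruction of Grigoriev and Laurent by a closest vector problem in a lattice. It proves positivity of the pseudomoments by list decoding.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Sum-of-Squares and Quadratic Forms on the Hypercube}

We study the sum-of-squares (SOS) relaxations of the problem
\[
\OPT(Q):=\max_{x\in\{\pm1\}^n}Q(x),\qquad Q(x)=\sum_{i\ne j}Q_{ij}x_ix_j ,
\]
where $Q$ is a real symmetric matrix with zero diagonal. Such a form has mean zero, so $\OPT(Q)$ is the advantage of the best assignment over a random one. It is positive unless $Q=0$.

\begin{definition}[Pseudoexpectation and integrality ratio]
A \emph{pseudoexpectation of degree $2r$} is a linear functional $\tEE$ on real polynomials of degree at most $2r$ such that $\tEE[1]=1$, $\tEE[(x_i^2-1)p]=0$ when $\deg p\le2r-2$, and $\tEE[p^2]\ge0$ when $\deg p\le r$. Let $\SOS_r(Q)$ be the maximum of $\tEE[Q(x)]$ over these functionals, and put
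\[
K(n,r):=\sup_{Q\ne0}\frac{\SOS_r(Q)}{\OPT(Q)}.
\]
\end{definition}

Both ends of the hierarchy are understood. At the bottom, $K(n,1)$ is the Grothendieck constant of the complete graph, which is $\Theta(\log n)$ \cite{NRT,CW,AMMN}. At the top, $K(n,r)=1$ for $r\ge n/2$ \cite{FSP}, and the following result shows that this degree is necessary.

\begin{theorem}[\cite{Gri1,Lau}]\label{thm:GL}
For odd $n\ge3$ there is a pseudoexpectation of degree $n-1$ with $\tEE[(\sum_ix_i)^2]=0$.
\end{theorem}

Since $(\sum_ix_i)^2\ge1$ on the hypercube for odd $n$, we obtain, discarding one variable if $n$ is even,
\begin{equation}\label{eq:GL}
K(n,r)\ge1+1/n\qquad(1\le r<n/2).
\end{equation}
Kunisky and Moore \cite{KM} computed the whole spectrum of the pseudomoment matrix behind Theorem~\ref{thm:GL}. The gap in \eqref{eq:GL} is tiny, however. It is consistent with the hierarchy being almost exact at degree $n/2$, and with a bounded ratio at degree $\sqrt n$. We ask how $K(n,r)$ actually falls from $\log n$ to $1$.

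\subsection{Main Results and Proof Ideas}

\begin{theorem}\label{thm:main}
There are absolute constants $c,C>0$ such that the following hold for all integers $1\le r<n/2$, with $\eps:=1-2r/n$.
\begin{enumerate}
\item If $r\le n/4$, then
\[
c\log\frac nr\ \le\ K(n,r)-1\ \le\ C\log\frac nr .
\]
\item If $r\ge n/4$, then
\[
c\left(\frac{\eps^2}{\log^2(2/\eps)}+\frac1n\right)\ \le\ K(n,r)-1\ \le\ C\left(\eps^2+\frac1n\right).
\]
\end{enumerate}
\end{theorem}

The upper bound in Part 2 is essentially due to Slot and Laurent \cite{SL}. To our knowledge the other three bounds are new, apart from the case $r=O(1)$ of the upper bound in Part 1 and the cases quoted above. The instances for Part 2 can be turned into graphs.

\begin{theorem}\label{thm:cut}
There is an absolute constant $c>0$ such that, for all $1\le r<n/2$ and $\eps=1-2r/n$, some graph on $n$ vertices with nonnegative weights has a degree $2r$ SOS value for Max-Cut exceeding its maximum cut by a factor of at least
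\[
1+c\left(\frac{\eps^4}{\log^4(2/\eps)}+\frac1{n^2}\right).
\]
\end{theorem}

Thus SOS approximates Max-Cut within $1+o(1)$ on all graphs if and only if its degree is at least $(1-o(1))n$. At such degrees the pseudomoment matrix has $2^{(1-o(1))n}$ rows. By contrast, Max-Cut with polynomially bounded integer weights can be solved exactly in time $O(1.74^n)$ \cite{Wil}.

We do not remove the logarithms in Part 2. For the Max-Cut ratio, our bounds leave the exponent of $\eps$ between $2$ and $4$.

The upper bound in Part 1 conditions on $r-1$ random coordinates, which leaves a covariance of operator norm $O(n/r)$. A Gaussian with such a covariance can be confined to a box of side $O(\sqrt{\log(n/r)})$ while keeping half of its covariance. The lower bound in Part 1 uses random linear forms that have Gaussian tails on every true assignment, but that SOS believes to equal $\pm1$.

The lower bound in Part 2 is the longest argument. The Grigoriev--Laurent instance asks for a single linear form to take a value outside the lattice in which it lies. We take $m\approx\eps^2n$ linear forms $Ax$ with values in a lattice $L$, and a target at distance $\Omega(\sqrt m)$ from $L$. The target is only seen to be far from $L$ through certain high frequencies. We delete these from a narrow probability distribution around the target and obtain a signed weight. We show that this weight is nonnegative on $|g|^2$ whenever the spectrum of $g$ lies in few small balls. A polynomial of degree below $n/2$ has Fourier transform, on the torus, biased toward the origin. After projection by $A$, that bias confines its spectrum to a list-decoding set, which is covered by few balls.

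\subsection{Related Work}

Further proofs and extensions of Theorem~\ref{thm:GL} appear in \cite{BGP,LPWY,KM}. Constant gaps at degree $cn$, for small constants $c$, follow from lower bounds for random constraint satisfaction \cite{Gri2,Sch,Tul}. Kothari and Lin \cite{KL} transfer SOS lower bounds for such problems to exponential size bounds for general semidefinite relaxations. Our results concern the SOS hierarchy only. Arora et al.\ \cite{ABHKS} proved conditional hardness of approximating $\OPT(Q)$ within $\log^\gamma n$ for some $\gamma>0$.

Several of our ingredients have precedents. Rounding by conditioning is from \cite{BRS}, and bounding a conditional covariance by the error of a linear estimator is as in \cite{EM}. The kernel rounding in Section~\ref{sec:kernel} is that of \cite{FF,SL}. In Section~\ref{sec:low}, the use of Gaussian tails follows Khot and O'Donnell \cite{KO}, and the pseudoexpectation is the Grigoriev--Schoenebeck one, for Hadamard code constraints as in \cite{Tul,Chan}. Certifying distance to a lattice by dual vectors is due to Aharonov and Regev \cite{AR}, and quotients by good codes were studied by Khot and Naor \cite{KN}. The symmetrization argument in Appendix~\ref{app:hash} is adapted from Wootters \cite{Woo}.

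\subsection{Notation}

Implied constants are absolute. We write $\|\cdot\|$ for the Euclidean norm of a vector and the operator norm of a matrix, and $e(t):=e^{2\pi it}$. For $t\in\TT:=\RR/\ZZ$, $|t|$ is the distance to the nearest integer. For $\theta\in\TT^m$ we set $|\theta|:=\sum_j|\theta_j|$ and $B(R):=\{\theta:|\theta|\le R\}$. The Fourier transform of $g\in\ell^2(\ZZ^m)$ is $\widehat g(\theta):=\sum_ug(u)e(-\theta\cdot u)$, and the \emph{spectrum} of $g$ is the support of $\widehat g$.

\section{Preliminaries}

\subsection{Pseudoexpectations}

We use three elementary facts.
\begin{itemize}
\item[(F1)] $Q(y)\le\OPT(Q)$ for all $y\in[-1,1]^n$, because $Q$ is multilinear.
\item[(F2)] Let $\tEE$ have degree $2r$, and let $l_1,\dots,l_N$ be affine functions with $\tEE[(l_i^2-1)p]=0$ whenever $\deg p\le2r-2$. Then $p\mapsto\tEE[p(l_1,\dots,l_N)]$ is a pseudoexpectation of degree $2r$. In particular we may append constant coordinates, and $K(n,r)$ is nondecreasing in $n$.
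\item[(F3)] Suppose $\deg f\le2r$ and $f$ does not agree on the hypercube with a sum of squares of polynomials of degree at most $r$. Then $\tEE[f]<0$ for some $\tEE$ of degree $2r$. Indeed, the cone of such sums is closed. A separating functional has a nonzero positive semidefinite moment matrix with constant diagonal, so it can be normalized.
\end{itemize}

\subsection{A Lattice from a Low-Density Code}\label{sec:lattice}

Gallager \cite{Gal} proved that there is $\delta>0$ with the following property. For every large $m$ divisible by $6$, there are $h_1,\dots,h_{m/2}\in\{0,1\}^m$, each of weight $6$ and together covering each coordinate three times, whose span $\mathcal C\subseteq\FF_2^m$ has a dual $\mathcal C^\perp$ of minimum distance at least $\delta m$. For such $m$, let $L\subseteq\ZZ^m$ be generated by the $h_c$ and by twice the standard basis vectors. We call these $3m/2$ vectors the \emph{generators}. Thus $L=\{u:u\bmod2\in\mathcal C\}$.

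We have $|\mathcal C|\le2^{m/2}$, and a Hamming ball of radius $m/10$ has at most $2^{0.47m}$ points. So we may fix $b\in\{0,1\}^m$ such that
\begin{equation}\label{eq:far}
\|u\|^2\ge m/10\qquad\text{for all }u\in b+L.
\end{equation}
The annihilator of $L$ in $\TT^m$ is $\Gamma:=\frac12\mathcal C^\perp$. With $\Delta:=\delta/8$,
\begin{equation}\label{eq:dual}
|\gamma|\ge4\Delta m\qquad\text{for all nonzero }\gamma\in\Gamma.
\end{equation}

\begin{definition}[Thin sets]
A subset of $\TT^m$ is \emph{$\alpha$-thin} if it is covered by at most $e^{\alpha m}$ sets of the form $\theta+\Gamma+B(\alpha m)$.
\end{definition}

The next lemma gives a list-decodable code with short columns in $L$. Its proof is in Appendix~\ref{app:hash}.

\begin{lemma}[List decoding]\label{lem:hash}
Fix a constant $\alpha>0$, on which the constants in this lemma may depend. Let $0<\eps\le1$ and $\ell:=\log(2/\eps)$. If $m\ge C\ell$ and $n\ge Cm\ell/\eps^2$ for a large constant $C$, then there is a nonnegative integer matrix $A$ with columns $a_1,\dots,a_n\in L$ such that
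\begin{equation}\label{eq:norms}
\|a_i\|_1=O(\ell),\qquad\sum_i\|a_i\|^2=O(n\ell),\qquad\|A\one\|^2=O(n^2\ell^2/m),
\end{equation}
and such that, for every $\omega\in\TT^n$, the following set is $\alpha$-thin:
\[
\mathcal L(\omega):=\Big\{\theta\in\TT^m:\sum_{i=1}^n\cos2\pi(\omega_i+\theta\cdot a_i)\ge\eps n/6\Big\}.
\]
\end{lemma}

\section{Proof of the Upper Bounds}

\subsection{Conditioning and Confined Gaussians}

\begin{lemma}\label{lem:gauss}
Let $k\ge2$, and let $\mathcal S$ be the set of $\Sigma\succeq0$ with $\|\Sigma\|\le k$ and all $\Sigma_{jj}\le1$. Then $\langle Q,\Sigma\rangle\le O(\log k)\,\OPT(Q)$ for all $\Sigma\in\mathcal S$.
\end{lemma}

\begin{proof}
Let $S$ be the maximum of $\langle Q,\cdot\rangle$ over $\mathcal S$, and take a positive definite $\Sigma\in\mathcal S$. Choose $1\le T=O(\sqrt{\log k})$ with $\pi^2e^{-(T^2-1)/2}\le1/k$. Define $h(t)$ to be $1$ for $|t|\le T$, to be $\cos^4(\frac\pi2(|t|-T))$ for $T\le|t|\le T+1$, and to be $0$ otherwise. Then $\psi:=-\log h$ is even and convex, and $h\psi''\le\pi^2$.

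Let $y$ have density proportional to $e^{-U}$, where $U(y)=\frac12y^\top\Sigma^{-1}y+\sum_j\psi(y_j)$. It has mean zero. Since $\nabla^2U\succeq\Sigma^{-1}$, the Brascamp--Lieb inequality \cite{BL} gives $\Cov(y)\preceq\Sigma$. Integration by parts, which has no boundary terms, gives $\EE[y\nabla U^\top]=I$ and $\EE[\nabla U\nabla U^\top]=\EE[\nabla^2U]$. By Cauchy--Schwarz,
\[
\Cov(y)\succeq\big(\Sigma^{-1}+\mathrm{diag}(\EE\psi''(y_j))\big)^{-1}.
\]
The density of $y_j$ is proportional to $h(t)g(t)$, where $g(t)=e^{-t^2/(2\Sigma_{jj})}g_0(t)$. The function $g_0$ is even and, by Pr\'ekopa's theorem on marginals, log-concave. It is therefore nonincreasing in $|t|$, and
\[
\EE\psi''(y_j)\le\pi^2g(T)/g(1)\le\pi^2e^{-(T^2-1)/2}\le1/k.
\]
As $I/k\preceq\Sigma^{-1}$, we conclude that $\Sigma/2\preceq\Cov(y)\preceq\Sigma$. Hence $2(\Sigma-\Cov(y))\in\mathcal S$, and (F1) yields
\[
\langle Q,\Sigma\rangle=\EE Q(y)+\langle Q,\Sigma-\Cov(y)\rangle\le(T+1)^2\OPT(Q)+S/2.
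\]
Positive definite matrices are dense in $\mathcal S$, so $S\le2(T+1)^2\OPT(Q)$.
\end{proof}

\begin{proposition}\label{prop:upper1}
For $1\le r\le n$, $K(n,r)=O(\log(2n/r))$.
\end{proposition}

\begin{proof}
Let $\tEE$ have degree $2r$ and put $X:=\tEE[xx^\top]$. If $r=1$, apply Lemma~\ref{lem:gauss} to $X$, whose norm is at most $n$. Otherwise let $J\subseteq[n]$ be a uniformly random set of size $s:=r-1$. For $\sigma\in\{\pm1\}^J$, let $1_\sigma$ be the polynomial of degree $s$ indicating $x_J=\sigma$. Draw $\sigma$ with probability $\tEE[1_\sigma]$. Then $\tEE_\sigma[p]:=\tEE[1_\sigma p]/\tEE[1_\sigma]$ is a pseudoexpectation of degree $2$. Terms with $\tEE[1_\sigma]=0$ contribute nothing to moments of degree at most $2$, by Cauchy--Schwarz. Let $\mu\in[-1,1]^n$ be the mean of $\tEE_\sigma$, and let $\Sigma$ be its covariance averaged over $J$ and $\sigma$. Then $X=\EE[\mu\mu^\top]+\Sigma$.

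Pad $x_J$ with zeros. It is constant under $\tEE_\sigma$, and a covariance is dominated by the second moment matrix about any constant vector. Therefore
\[
\Sigma\preceq\EE_J\,\tEE\Big[\big(x-\tfrac nsx_J\big)\big(x-\tfrac nsx_J\big)^\top\Big]
=\Big(\frac ns-1+a\Big)I-aX\preceq\frac nsI,
\]
where $a=\frac{n-s}{s(n-1)}\in[0,1]$. Now bound $\EE Q(\mu)$ by (F1), and $\langle Q,\Sigma\rangle$ by Lemma~\ref{lem:gauss} with $k=2n/r$.
\end{proof}

\subsection{Kernel Rounding}\label{sec:kernel}

\begin{proposition}[cf.\ \cite{SL}]\label{prop:upper2}
For $n/4\le r<n/2$ and $\eps=1-2r/n$, $K(n,r)\le1+O(\eps^2+1/n)$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:upper1} we may assume that $n$ is large. Let $z$ be uniform on $\{\pm1\}^n$. The polynomials $\phi_k(z):=\binom nk^{-1/2}\sum_{|S|=k}\prod_{i\in S}z_i$ are orthonormal. Multiplication by $\sum_iz_i$ is tridiagonal in this family, with zero diagonal and off-diagonal entries $\sqrt{(k+1)(n-k)}$. With $d:=\lfloor\sqrt n\rfloor$, let $u$ be the normalization of $\sum_{j=1}^d\sin(\frac{\pi j}{d+1})\phi_{r+1-j}$. Then
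\[
\lambda_1:=\frac1n\EE\Big[u^2\sum_iz_i\Big]\ge\sqrt{1-(\eps+2d/n)^2}\,\cos\frac\pi{d+1}.
\]
By symmetry and Cauchy--Schwarz, $\lambda_2:=\EE[u^2z_1z_2]\ge(n\lambda_1^2-1)/(n-1)$. This is at least $1/2$, and at least $1-O(\eps^2+1/n)$.

Given $\tEE$, draw $y\in\{\pm1\}^n$ with probability $2^{-n}\tEE[u(x_1y_1,\dots,x_ny_n)^2]$. Then $\EE[y_iy_j]=\lambda_2\tEE[x_ix_j]$ for $i\ne j$, so $\OPT(Q)\ge\lambda_2\SOS_r(Q)$.
\end{proof}

\section{Proof of the Lower Bound at Low Degrees}\label{sec:low}

\begin{proposition}\label{prop:low}
For all sufficiently small $\eta>0$, all $r\ge1$ and all $n\ge r\eta^{-36}$, we have $K(n,r)\ge\frac1{12}\log(1/\eta)$.
\end{proposition}

\subsection{The Instance}

Let $q=4^k$ be the least power of $4$ that is at least $\eta^{-3}$. Set
\[
R:=\lceil\eta^{-2}\rceil,\qquad D:=\lceil\eta^{-5}\rceil,\qquad N:=4000\,r\,q^6D^2,\qquad M:=DN.
\]
On $\FF_2^{2k}$ let $\beta(j):=(-1)^{j_1j_2+\dots+j_{2k-1}j_{2k}}$. It satisfies $\sum_j\beta(j)\beta(j+t)=0$ for $t\ne0$. For $c\in[M]$ and $j\in\FF_2^{2k}$, choose independent uniform indices $i(c,j)\in[N]$ and signs $\sigma(c,j)$. Define
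\[
s_c(z):=\frac1{\sqrt q}\sum_j\beta(j)\sigma(c,j)z_{i(c,j)},\qquad
F(x,z):=\sum_{c=1}^M\Big(\eta x_c^2-\big(x_c-s_c(z)\big)^2\Big).
\]
We will replace each variable by an average of $R$ Boolean variables. Let $G\subset[-1,1]$ be the set of the $R+1$ possible averages.

\begin{lemma}\label{lem:random}
With positive probability, both of the following hold.
\begin{enumerate}
\item $F(x,z)\le9\eta M/\log(1/\eta)$ for all $x\in G^M$ and $z\in G^N$.
\item For every $T\subseteq[M]$ with $1\le|T|\le4r$, the indices $i(c,j)$ with $c\in T$ take more than $(q-\frac32)|T|$ distinct values.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\lambda:=\log(1/\eta)$. For $|x|\le1$ and real $s$,
\[
\eta x^2-(x-s)^2\le\varphi(s):=\min(2\eta s^2,\eta)-\one\{|s|\ge2\}.
\]
Fix $z$ and let $v:=\|z\|^2/N$. Each $s_c(z)$ has variance $v$, and is a sum of $q$ independent symmetric terms bounded by $q^{-1/2}$. If $v\le4/\lambda$, then $\EE\varphi(s_c)\le8\eta/\lambda$. Otherwise the Berry--Esseen theorem gives
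\[
\PP(|s_c|\ge2)\ge\PP\big(|\mathcal N(0,1)|\ge\sqrt\lambda\big)-O(\sqrt{\lambda/q})\ge\eta,
\]
and so $\EE\varphi(s_c)\le0$. Since $|\varphi|\le1$, Hoeffding's inequality bounds the probability that $\frac1M\sum_c\varphi(s_c)>8\eta/\lambda+\eta^2$ by $e^{-\eta^4M/2}\le e^{-N/(2\eta)}$. A union bound over the $(R+1)^N$ choices of $z$ shows that the first claim fails with probability less than $1/2$.

If the second claim fails for a set of size $t$, then at least $t':=\lceil3t/2\rceil$ of its $qt$ indices repeat an earlier one. This has probability at most $\binom{qt}{t'}(qt/N)^{t'}\le(2q^2t/N)^{3t/2}$. Summing over sets gives at most
\[
\sum_{t=1}^{4r}\big(e\,2^{3/2}q^3D\sqrt{t/N}\big)^t\le\sum_{t\ge1}4^{-t}=\frac13.\qedhere
\]
\end{proof}

\subsection{The Pseudoexpectation}

Fix an outcome as in Lemma~\ref{lem:random}.

\begin{lemma}\label{lem:pe}
There is a pseudoexpectation of degree $2r$ in the variables $z$ with $\tEE[(s_c^2-1)p]=0$ for all $c$ and all $p$ of degree at most $2r-2$.
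\end{lemma}

\begin{proof}
Call a subset of $\FF_2^{2k}$ a \emph{word} if it has even size and its elements sum to zero. Words form a group under symmetric difference, and a nonempty word has size at least $4$. For a family $w=(w_c)_{c\in[M]}$ of words, let $|w|$ count the nonempty ones. Let $\partial w\subseteq[N]$ be the set of indices occurring an odd number of times among the $i(c,j)$ with $j\in w_c$, and let $\chi(w)$ be the product of the corresponding signs $\sigma(c,j)$. Both $\partial$ and $\chi$ are homomorphisms. Each repeated index cancels at most two occurrences, so Lemma~\ref{lem:random} gives
\begin{equation}\label{eq:expand}
|\partial w|\ge4|w|-3|w|=|w|\qquad\text{whenever }|w|\le4r.
\end{equation}

For $|S|\le2r$, define $\tEE[\prod_{i\in S}z_i]:=\chi(w)$ if $S=\partial w$ for some $w$ with $|w|\le2r$, and define it to be $0$ otherwise. By \eqref{eq:expand}, such a $w$ is unique. Extend $\tEE$ using $z_i^2=1$.

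Relate two sets of size at most $r$ if their symmetric difference is $\partial w$ with $|w|\le2r$. This relation is transitive. Indeed, the sum of two witnesses has $|w|\le4r$ and $|\partial w|\le2r$, and hence $|w|\le2r$. On each equivalence class the moment matrix equals $\xi\xi^\top$, where $\xi_S$ is the value of $\chi$ on the witness relating $S$ to a fixed representative. Thus $\tEE$ is a pseudoexpectation.

Fix $c$, put $\zeta_j:=\sigma(c,j)z_{i(c,j)}$, and let $p$ be a monomial of degree at most $2r-2$. Two different pairs $\{j,j'\}$ with the same nonzero sum together form a word. Adding this word to a witness and using \eqref{eq:expand} shows that $\tEE[p\,\zeta_j\zeta_{j'}]$ depends only on $t=j+j'$. Call it $m_t$. Then
\[
\tEE[p(s_c^2-1)]=\frac1q\sum_{t\ne0}m_t\sum_j\beta(j)\beta(j+t)=0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:low}]
Substituting averages turns $F$ into a form in $R(M+N)\le r\eta^{-36}$ Boolean variables. Each $s_c$ has at most one repeated index, so its coefficient vector has squared norm at most $2$. The trace of $F$ therefore lies in $[-3M,0]$, and the substitution divides it by $R$. Delete the diagonal to obtain $Q$. On the hypercube, $F\le Q\le F+3\eta^2M$, and so $\OPT(Q)\le12\eta M/\log(1/\eta)$.

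Now set every copy of $z_i$ equal to $z_i$, and every copy of $x_c$ equal to $s_c(z)$. By Lemma~\ref{lem:pe} and (F2), this defines a pseudoexpectation of degree $2r$, under which $\tEE[Q]\ge\tEE[F]=\eta M$.
\end{proof}

\section{Proof of the Lower Bound at High Degrees}

\subsection{A Signed Weight on the Lattice}

By \eqref{eq:far}, every probability distribution on $b+L$ has second moment at least $m/10$. We construct a signed one that does better, and that is positive on squares of functions with thin spectrum.

\begin{proposition}\label{prop:weight}
There is an absolute constant $\alpha>0$ such that, for all large $m$ divisible by $6$, some $W:\ZZ^m\to\RR$ has the following properties.
\begin{enumerate}
\item $\sum_uW(u)|g(u)|^2\ge0$ for every $g\in\ell^2(\ZZ^m)$ with $\alpha$-thin spectrum.
\item $\sum_{u\in b+L}W(u)=1$ and $\sum_{u\in b+L}W(u)\|u\|^2\le m/50$.
\item $\sum_u|W(u)|^{1/2}(1+\|u\|^2)\le e^{O(m)}$.
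\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Construction.} Let $\rho:=\Delta/16$. Fix a smooth, even, real function $\phi$ on $\TT$, supported in $[-\rho/2,\rho/2]$, with $\int\phi^2=1$. Then $\tau:=\phi*\phi$ is the Fourier transform of a symmetric probability distribution $\mu$ on $\ZZ$ with finite variance. Choose a constant $\kappa\in(0,1/2]$ such that $\nu_1:=(1-\kappa)\delta_0+\kappa\mu$ has variance at most $1/200$, and let $\nu:=\nu_1^{\otimes m}$. If $\sE\subseteq[m]$ contains each coordinate independently with probability $\kappa$, then
\begin{equation}\label{eq:erase}
\widehat\nu(\theta)=\EE_{\sE}\prod_{j\in\sE}\tau(\theta_j).
\end{equation}
Define $D$ by $\widehat D:=\widehat\nu\,\one_{B(\Delta m)}$. It is real, and $|D|\le1$. Set
\[
\beta:=\kappa\Delta/384,\qquad s:=\rho\kappa\Delta/100,\qquad\alpha:=\beta^2s.
\]
Choose $w_1:\ZZ\to\RR$ so that $\widehat w_1$ is smooth, even and supported in $[-s,s]$, has integral $1$, and satisfies $0\le\widehat w_1\le(1+\beta)/(2s)$. Then $w_1$ decays faster than any power, and
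\begin{equation}\label{eq:window}
|w_1|\le1,\qquad\sum_uw_1(u)^2\le\frac{1+\beta}{2s},\qquad\sum_u\nu_1(u)w_1(u)^2\ge1-s^2.
\end{equation}
The last bound follows from $1-w_1(u)^2\le4\pi^2s^2u^2$. Finally, put $w:=w_1^{\otimes m}$ and
\[
W_0:=w^2(D+\zeta),\qquad\zeta:=(2s)^me^{-3\beta m}.
\]
The function $W$ will be a positive multiple of $W_0$.

\emph{Positivity.} Let the spectrum of $g$ be covered by $\theta_l+\Gamma+B(\alpha m)$ for $1\le l\le e^{\alpha m}$. Then $H:=\widehat{wg}$ is supported on
\[
S:=\bigcup_l\big(\theta_l+\Gamma+B(\alpha m)+[-s,s]^m\big).
\]
Each point of $S$ is within distance $2sm$ of some $\theta_l+\Gamma$. Write $\theta\sim\theta'$ if $|\theta-\theta'|\le\Delta m$. By \eqref{eq:erase},
\begin{equation}\label{eq:form}
\sum_uD(u)|w(u)g(u)|^2=\EE_{\sE}\iint_{S\times S}\one\{\theta\sim\theta'\}\prod_{j\in\sE}\tau(\theta_j-\theta'_j)\,H(\theta)\overline{H(\theta')}\,d\theta\,d\theta'.
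\end{equation}
We show that the double integral is nonnegative for almost all $\sE$.

Consider the differences $\xi\in\theta_l-\theta_{l'}+\Gamma$ with $\Delta m/4\le|\xi|<2\Delta m$. By \eqref{eq:dual}, each pair $(l,l')$ gives at most one. Each such $\xi$ has at least $\Delta m/4$ coordinates with $|\xi_j|>2\rho$. Call $\sE$ \emph{good} if, for every such $\xi$, it contains at least $\kappa\Delta m/8$ of these coordinates. By the Chernoff bound,
\[
\PP(\sE\text{ is not good})\le e^{2\alpha m}e^{-\kappa\Delta m/32}\le e^{-6\beta m}.
\]

Let $\sE$ be good. We claim that, for $\theta,\theta'\in S$,
\begin{equation}\label{eq:gap}
\theta\sim\theta'\ \text{ and }\ |\theta_j-\theta'_j|\le\rho\text{ for all }j\in\sE
\quad\Longrightarrow\quad|\theta-\theta'|\le\Delta m/2.
\end{equation}
Indeed, $\theta-\theta'=\xi+\xi'$ with $\xi\in\theta_l-\theta_{l'}+\Gamma$ and $|\xi'|\le4sm$, so that $|\xi|<2\Delta m$. If $|\xi|\ge\Delta m/4$, then $|\xi'_j|>\rho$ for at least $\kappa\Delta m/8$ coordinates, contradicting $4s<\rho\kappa\Delta/8$. Hence $|\theta-\theta'|\le\Delta m/4+4sm\le\Delta m/2$.

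For $z\in\TT^{\sE}$ let $\phi_z(\theta):=\prod_{j\in\sE}\phi(\theta_j-z_j)$. The product in \eqref{eq:form} equals $\int\phi_z(\theta)\phi_z(\theta')\,dz$. By \eqref{eq:gap}, $\sim$ is an equivalence relation on $\{\theta\in S:\phi_z(\theta)\ne0\}$. It has finitely many classes, since they are more than $\Delta m$ apart. The double integral thus equals
\[
\int\sum_{\text{classes }\mathcal K}\Big|\int_{\mathcal K}\phi_zH\Big|^2dz\ge0.
\]

For arbitrary $\sE$, since $|\tau|\le1$, Schur's test bounds the double integral in absolute value by $V\sum_u|wg|^2$. Here $V$ is the largest volume of the intersection of $S$ with a ball of radius $\Delta m$. By \eqref{eq:dual}, such a ball meets at most one $\Gamma$-translate of each set $\theta_l+B(\alpha m)+[-s,s]^m$. On $B(\alpha m)+[-s,s]^m$ we have $\sum_j(|\theta_j|-s)_+\le\alpha m$. Markov's inequality with $\lambda:=1/(\beta s)$ therefore gives
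\[
V\le e^{\alpha m}\,e^{\lambda\alpha m}(2s+2/\lambda)^m\le(2s)^me^{3\beta m}.
\]
So \eqref{eq:form} is at least $-e^{-6\beta m}V\sum_u|wg|^2\ge-\zeta\sum_u|wg|^2$. This is the first property for $W_0$.

\emph{Moments.} Let $P(u)$ be $1$ or $\|u\|^2$. The function $w^2P$ decays rapidly, and its spectrum lies in $[-2s,2s]^m\subseteq B(\Delta m)$. The spectrum of $W_0P$ then lies in $B(2\Delta m)$, which meets $\Gamma$ only at $0$. Since $\one_{b+L}(u)=|\Gamma|^{-1}\sum_{\gamma\in\Gamma}e(\gamma\cdot(b-u))$, and since $\widehat D=\widehat\nu$ on the spectrum of $w^2P$,
\[
|\Gamma|\sum_{u\in b+L}W_0P=\sum_{u\in\ZZ^m}W_0P=\sum_{u\in\ZZ^m}w^2(\nu+\zeta)P.
\]
By \eqref{eq:window}, $Z:=\sum_uw^2\nu\ge(1-s^2)^m\ge e^{-\beta m}$, and
\[
\sum_uw^2\nu\|u\|^2\le\frac{mZ}{100},\qquad\zeta\sum_uw^2\|u\|^2\le O(m)\,e^{-2\beta m}.
\]
For large $m$, the normalization $W:=W_0/\sum_{u\in b+L}W_0$ thus has the second property. It also satisfies $|W|\le2^{m+1}e^{\beta m}w^2$, which gives the third.
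\end{proof}

\subsection{Spectra of Low-Degree Polynomials}

In this subsection $x$ is uniform on $\{0,1\}^n\subset\ZZ^n$. The affine change of variables from $\{\pm1\}^n$ preserves degree. Let $h(\omega):=\sum_i\cos2\pi\omega_i$ for $\omega\in\TT^n$.

\begin{lemma}\label{lem:bias}
Let $0<\eps\le1-2r/n$ and $\deg p\le r$, and put $P(\omega):=2^{-n/2}\sum_{x\in\{0,1\}^n}p(x)e(-\omega\cdot x)$. Then
\[
\int_{h(\omega)<\eps n/6}|P(\omega)|^2d\omega\le e^{-\eps^2n/36}\,\EE p^2.
\]
\end{lemma}

\begin{proof}
Let $\lambda:=\eps/3$. The Fourier coefficients of $e^{-\lambda\cos2\pi t}$ at $0$ and $\pm1$ are the Bessel values $I_0=I_0(\lambda)$ and $-I_1=-I_1(\lambda)$. Their power series give $I_0\le e^{\lambda^2/4}$ and $I_1\ge\lambda/2$, so $a:=I_1/I_0\in[\lambda/3,1)$. Now $\int|P|^2e^{-\lambda h}$ is the quadratic form in $p$ of the $n$th tensor power of $I_0\left(\begin{smallmatrix}1&-a\\-a&1\end{smallmatrix}\right)$. Its eigenvalue on a Walsh character of degree $k\le r$ is
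\[
I_0^n(1-a)^{n-k}(1+a)^k\le I_0^ne^{-a(n-2k)}\le e^{n\lambda^2/4-\lambda\eps n/3}.
\]
Multiplying by $e^{\lambda\eps n/6}$ gives the claim.
\end{proof}

\begin{lemma}\label{lem:almost}
Let $W$ and $\alpha$ be as in Proposition~\ref{prop:weight}, and let $A$ be given by Lemma~\ref{lem:hash} for this $\alpha$. If $\eps\le1-2r/n$, $\deg p\le r$ and $t\in\ZZ^m$, then
\[
\EE\big[W(Ax-t)p(x)^2\big]\ge-2\|W\|_\infty e^{-\eps^2n/72}\,\EE p^2.
\]
\end{lemma}

\begin{proof}
For $\omega\in\TT^n$ define $g_\omega(u):=2^{-n/2}\sum_{x:Ax-t=u}p(x)e(-\omega\cdot x)$. By orthogonality,
\[
\EE\big[W(Ax-t)p^2\big]=\int\sum_uW(u)|g_\omega(u)|^2d\omega,\qquad\int\|g_\omega\|^2d\omega=\EE p^2.
\]
Moreover $\widehat g_\omega(\theta)=e(\theta\cdot t)P(\omega+A^\top\theta)$. Let $g'_\omega$ have Fourier transform $\widehat g_\omega\one_{\mathcal L(\omega)}$. Its spectrum is $\alpha$-thin, so $\sum_uW|g'_\omega|^2\ge0$. The set $\mathcal L(\omega)$ is defined by $h(\omega+A^\top\theta)\ge\eps n/6$. Integrating first in $\omega$ and using Lemma~\ref{lem:bias} gives
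\[
\int\|g_\omega-g'_\omega\|^2d\omega\le e^{-\eps^2n/36}\,\EE p^2.
\]
Replacing $g'_\omega$ by $g_\omega$ changes the sum by at most $2\|W\|_\infty\|g_\omega-g'_\omega\|\,\|g_\omega\|$. Cauchy--Schwarz in $\omega$ finishes the proof.
\end{proof}

We now choose the target by averaging.

\begin{proposition}\label{prop:cvp}
Let $r\ge1$, $0<\eps\le1-2r/n$ and $\ell:=\log(2/\eps)$. Suppose $\eps^2n\ge C_0\ell^2$ for a large absolute constant $C_0$. Then there are $m=\Theta(\eps^2n/\ell)$, a nonnegative $m\times n$ matrix $A$ satisfying \eqref{eq:norms}, and $y\in\RR^m$ with $\|y\|^2=O(n\ell)$, such that $f(z):=\|\frac12Az+y\|^2$ satisfies
\[
\min_{z\in\{\pm1\}^n}f(z)\ge m/10,\qquad\tEE[f]\le m/20
\]
for some pseudoexpectation $\tEE$ of degree $2r$.
\end{proposition}

\begin{proof}
Let $m$ be the largest multiple of $6$ that is at most $c_0\eps^2n/\ell$, for a small constant $c_0$. Once $C_0$ is large in terms of $c_0$, Lemma~\ref{lem:hash} and Proposition~\ref{prop:weight} apply. Let
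\[
v:=\EE\|A(x-\tfrac12\one)\|^2=\tfrac14\sum_i\|a_i\|^2.
\]
For $t\in-b+L$, put $y_t:=\frac12A\one-t$ and
\[
F_t(x):=\|Ax-t\|^2+\frac{m}{100(v+m)}\|y_t\|^2-\frac m{20}.
\]
For fixed $x$, the point $u=Ax-t$ ranges over $b+L$ as $t$ varies, and $y_t=u-A(x-\frac12\one)$. By Proposition~\ref{prop:weight}, the following sums converge absolutely and
\begin{equation}\label{eq:negative}
\sum_t\EE\big[W(Ax-t)F_t(x)\big]
=\sum_{u\in b+L}W(u)\Big(\|u\|^2+\frac{m(v+\|u\|^2)}{100(v+m)}-\frac m{20}\Big)\le-\frac m{50}.
\end{equation}

Suppose that every $F_t$ agrees on $\{0,1\}^n$ with a sum of squares of polynomials of degree at most $r$. Let $u_t$ maximize $|W|$ on $\{Ax-t:x\in\{0,1\}^n\}$. The $t$th term of \eqref{eq:negative} is at least $-|W(u_t)|\,\EE F_t$, and it is also bounded below by Lemma~\ref{lem:almost}. Taking the geometric mean of the two bounds, it is at least
\[
-\big(2\|W\|_\infty|W(u_t)|\big)^{1/2}e^{-\eps^2n/144}\,\EE F_t.
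\]
By \eqref{eq:norms}, $\EE F_t\le v+2\|y_t\|^2\le O(n^2\ell^2)(1+\|u_t\|^2)$. The point $t$ is determined by $u_t$ together with a value of $Ax$. These values are nonnegative integer vectors of $\ell^1$ norm $O(n\ell)$, so there are at most $O(n\ell/m)^m$ of them. By the third property of $W$, the left side of \eqref{eq:negative} is therefore at least
\[
-O(n\ell/m)^m\,e^{O(m)}\,n^2\ell^2\,e^{-\eps^2n/144}
\ge-\exp\Big(O\big(m\ell+m\log(1/c_0)\big)-\frac{m\ell}{144c_0}\Big).
\]
For small enough $c_0$ this is at least $-e^{-m}$, contradicting \eqref{eq:negative}.

So some $F_t$ is not such a sum of squares. Since $\|Ax-t\|^2$ is one, we must have $\|y_t\|^2<5(v+m)=O(n\ell)$. Also $\|Ax-t\|^2-m/20$ is not a sum of squares, as it differs from $F_t$ by a nonnegative constant. Put $y:=y_t$ and $z:=2x-\one$, so that $f(z)=\|Ax-t\|^2$. The two claims follow from \eqref{eq:far} and (F3).
\end{proof}

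\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:cut}}

In both proofs $\eps=1-2r/n$ and $\ell=\log(2/\eps)$. When $\eps^2n\ge C_1\ell^2$ for a large constant $C_1$, we have $1-2r/(n-2)\ge\eps/2$. We may then apply Proposition~\ref{prop:cvp} with $n-2$ variables and $\eps/2$ in place of $\eps$. We write $m,A,y,f,\tEE$ for the result, and $E_0:=\frac14\sum_i\|a_i\|^2+\|y\|^2=O(n\ell)$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The upper bounds are Propositions~\ref{prop:upper1} and~\ref{prop:upper2}. We next prove the lower bound of Part 2, for all $1\le r<n/2$. By \eqref{eq:GL}, it suffices to show $K(n,r)-1=\Omega(\eps^2/\ell^2)$ when $\eps^2n\ge C_1\ell^2$.

Introduce a variable $z_0$. On the hypercube, $\|\frac12Az+z_0y\|^2=E_0-Q(z_0,z)$ for a form $Q$ with zero diagonal. As $Q$ is even, $\OPT(Q)\le E_0-m/10$. Extending $\tEE$ by $z_0=1$ gives $\SOS_r(Q)\ge E_0-m/20$. In particular $Q\ne0$, and
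\[
K(n,r)-1\ge\frac{m}{20E_0}=\Omega(\eps^2/\ell^2).
\]

For the lower bound of Part 1, if $n/r$ exceeds a large constant, use Proposition~\ref{prop:low} with $\eta=(r/n)^{1/36}$. Otherwise $\log(n/r)=O(1)$ and $\eps\ge1/2$, so the bound just proved suffices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cut}]
Let $n'$ be the largest odd integer at most $n$. By Theorem~\ref{thm:GL}, the complete graph on $n'$ vertices has SOS value $n'^2/4$, while its maximum cut is $(n'^2-1)/4$. This gives a ratio of at least $1+1/n^2$, so we may assume $\eps^2n\ge C_1\ell^2$.

Take the vertices $1,\dots,n-2$ and two more, called $+$ and $-$. Give $\{i,j\}$ weight $\langle a_i,a_j\rangle/2\ge0$. Put $c_i:=\langle a_i,y\rangle$, and join $i$ to the vertex named by the sign of $c_i$, with weight $|c_i|$. Join $+$ to $-$ with weight $H:=\sum_i|c_i|$. Since $A$ is nonnegative, $H\le\|A\one\|\,\|y\|$. By \eqref{eq:norms}, the total weight is then $\Omega_0=O(n^2\ell^2/m)$.

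Some maximum cut separates $+$ from $-$. Indeed, if they are on the same side, moving $-$ gains $H$ and loses at most $H$. When $z_+=1$ and $z_-=-1$, the weight of the cut is
\[
\tfrac12\big(\Omega_0+H+E_0-f(z)\big).
\]
Extending $\tEE$ by these two constants, the SOS value exceeds the maximum cut by at least $m/40$. The ratio is thus at least $1+m/(40\Omega_0)=1+\Omega(\eps^4/\ell^4)$.
\end{proof}

\addcontentsline{toc}{section}{References}
\begin{thebibliography}{99}
\bibitem{AR} D.~Aharonov and O.~Regev. Lattice problems in NP $\cap$ coNP. \emph{J. ACM} 52, 2005.
\bibitem{AMMN} N.~Alon, K.~Makarychev, Y.~Makarychev, and A.~Naor. Quadratic forms on graphs. \emph{Invent. Math.} 163, 2006.
\bibitem{ABHKS} S.~Arora, E.~Berger, E.~Hazan, G.~Kindler, and M.~Safra. On non-approximability for quadratic programs. \emph{FOCS}, 2005.
\bibitem{BRS} B.~Barak, P.~Raghavendra, and D.~Steurer. Rounding semidefinite programming hierarchies via global correlation. \emph{FOCS}, 2011.
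\bibitem{BGP} G.~Blekherman, J.~Gouveia, and J.~Pfeiffer. Sums of squares on the hypercube. \emph{Math. Z.} 284, 2016.
\bibitem{BL} H.~J. Brascamp and E.~H. Lieb. On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems. \emph{J. Funct. Anal.} 22, 1976.
\bibitem{Chan} S.~O. Chan. Approximation resistance from pairwise-independent subgroups. \emph{J. ACM} 63, 2016.
\bibitem{CW} M.~Charikar and A.~Wirth. Maximizing quadratic programs: extending Grothendieck's inequality. \emph{FOCS}, 2004.
\bibitem{EM} A.~El Alaoui and A.~Montanari. An information-theoretic view of stochastic localization. \emph{IEEE Trans. Inform. Theory} 68, 2022.
\bibitem{FF} K.~Fang and H.~Fawzi. The sum-of-squares hierarchy on the sphere and applications in quantum information theory. \emph{Math. Program.} 190, 2021.
\bibitem{FSP} H.~Fawzi, J.~Saunderson, and P.~A. Parrilo. Sparse sums of squares on finite abelian groups and improved semidefinite lifts. \emph{Math. Program.} 160, 2016.
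\bibitem{Gal} R.~G. Gallager. \emph{Low-Density Parity-Check Codes}. MIT Press, 1963.
\bibitem{Gri1} D.~Grigoriev. Complexity of Positivstellensatz proofs for the knapsack. \emph{Comput. Complexity} 10, 2001.
\bibitem{Gri2} D.~Grigoriev. Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity. \emph{Theoret. Comput. Sci.} 259, 2001.
\bibitem{KN} S.~Khot and A.~Naor. Nonembeddability theorems via Fourier analysis. \emph{Math. Ann.} 334, 2006.
\bibitem{KO} S.~Khot and R.~O'Donnell. SDP gaps and UGC-hardness for Max-Cut-Gain. \emph{Theory Comput.} 5, 2009.
\bibitem{KL} P.~K. Kothari and A.~D. Lin. Exponential lower bounds on semidefinite programming relaxations for CSPs. arXiv:2612.02300, 2026.
\bibitem{KM} D.~Kunisky and C.~Moore. The spectrum of the Grigoriev-Laurent pseudomoments. arXiv:2203.05693, 2022.
\bibitem{Lau} M.~Laurent. Lower bound for the number of iterations in semidefinite hierarchies for the cut polytope. \emph{Math. Oper. Res.} 28, 2003.
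\bibitem{LT} M.~Ledoux and M.~Talagrand. \emph{Probability in Banach Spaces}. Springer, 1991.
\bibitem{LPWY} T.~Lee, A.~Prakash, R.~de Wolf, and H.~Yuen. On the sum-of-squares degree of symmetric quadratic functions. \emph{CCC}, 2016.
\bibitem{NRT} A.~Nemirovski, C.~Roos, and T.~Terlaky. On maximization of quadratic form over intersection of ellipsoids with common center. \emph{Math. Program.} 86, 1999.
\bibitem{Sch} G.~Schoenebeck. Linear level Lasserre lower bounds for certain $k$-CSPs. \emph{FOCS}, 2008.
\bibitem{SL} L.~Slot and M.~Laurent. Sum-of-squares hierarchies for binary polynomial optimization. \emph{Math. Program.} 197, 2023.
\bibitem{Tul} M.~Tulsiani. CSP gaps and reductions in the Lasserre hierarchy. \emph{STOC},  2009.
\bibitem{Wil} R.~Williams. A new algorithm for optimal 2-constraint satisfaction and its implications. \emph{Theoret. Comput. Sci.} 348, 2005.
\bibitem{Woo} M.~Wootters. On the list decodability of random linear codes with large error rates. \emph{STOC}, 2013.
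\end{thebibliography}

\appendix
\section{List Decoding: Proof of Lemma~\ref{lem:hash}}\label{app:hash}

\paragraph{Nearly trivial frequencies.}
For $\eta>0$, let $S_*$ be the set of $\theta\in\TT^m$ for which the average of $|\theta\cdot g|^2$ over the generators $g$ is at most $\eta^2$. This set is symmetric and contains $0$. We claim that it is $(\alpha/2)$-thin if $\eta$ is a small enough constant.

Write $\theta\in S_*$ as $w/2+\theta'$, with $w\in\{0,1\}^m$ and $|\theta'_j|\le1/4$. The sum of $|\theta\cdot g|$ over all generators is at most $\frac32\eta m$. The doubled basis vectors give $|\theta'|\le\frac34\eta m$. Each coordinate lies in three of the $h_c$, so
\[
\sum_c|h_c\cdot w/2|\le\tfrac32\eta m+3|\theta'|\le4\eta m.
\]
Hence at most $8\eta m$ of the numbers $h_c\cdot w$ are odd. Their parities determine $w/2$ modulo $\Gamma$, and for small $\eta$ there are at most $e^{\alpha m/2}$ such parity patterns. This proves the claim.

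\paragraph{The random matrix.}
Let $g$ be $0$ with probability $1/2$, and a uniformly random generator otherwise. Let $g'$ be an independent copy. Using $1-\cos2\pi t\ge8|t|^2$ on the event that exactly one of $g,g'$ is zero, we get
\[
|\EE e(\theta\cdot g)|^2=\EE\cos2\pi\theta\cdot(g-g')\le1-4\eta^2\qquad(\theta\notin S_*).
\]
Let $T:=\lceil\eta^{-2}\log(24/\eps)\rceil=O(\ell)$. Let the columns $a_i$ be independent, each a sum of $T$ independent copies of $g$. Then
\begin{equation}\label{eq:mix}
|\EE e(\theta\cdot a_i)|\le(\eps/24)^2\qquad(\theta\notin S_*).
\end{equation}
We have $\|a_i\|_1\le6T$, $\|g\|^2\le6$ and $\|\EE g\|^2\le3/m$. Therefore
\[
\EE\|a_i\|^2\le6T+3T^2/m,\qquad\EE\|A\one\|^2\le6nT+3n^2T^2/m.
\]
Since $T\le m\le n$, Markov's inequality gives \eqref{eq:norms} with probability at least $1/2$.

\paragraph{Covering the lists.}
Let $k:=\lceil(24/\eps)^2\rceil$. For $\Theta=(\theta_1,\dots,\theta_k)$ define
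\[
Y_\Theta(a):=\frac1k\sum_{l=1}^ke(\theta_l\cdot a),\qquad Z_\Theta:=|\mathrm{Re}\,Y_\Theta|+|\mathrm{Im}\,Y_\Theta|.
\]
Let $\xi_i$ be independent uniform signs. Symmetrization and the contraction principle \cite[Lemma 6.3 and Theorem 4.12]{LT}, followed by the triangle inequality in $l$, give
\[
\EE\sup_\Theta\Big|\frac1n\sum_i\big(Z_\Theta(a_i)-\EE Z_\Theta(a_i)\big)\Big|
\le8\,\EE\sup_\theta\Big|\frac1n\sum_i\xi_ie(\theta\cdot a_i)\Big|.
\]
Rounding $\theta$ to a grid of spacing $1/q$ changes the last average by at most $12\pi T/q$. By Hoeffding's inequality, its expected maximum over the $q^m$ grid points is $O(\sqrt{m\log q/n})$. Take $q:=\lceil10^5T/\eps\rceil$, so that $\log q=O(\ell)$. Since $n\ge Cm\ell/\eps^2$, the right side is at most $\eps/100$. So the supremum on the left is at most $\eps/24$ with probability at least $3/4$. Fix $A$ for which this bound and \eqref{eq:norms} both hold.

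Suppose that some $\mathcal L(\omega)$ contains $\theta_1,\dots,\theta_k$ with all pairwise differences outside $S_*$. By \eqref{eq:mix}, $\EE|Y_\Theta|^2\le1/k+(\eps/24)^2$, and hence $\EE Z_\Theta\le\eps/12$. Then
\[
\frac\eps6\le\frac1n\sum_i\mathrm{Re}\big(e(\omega_i)Y_\Theta(a_i)\big)\le\frac1n\sum_iZ_\Theta(a_i)\le\frac\eps{12}+\frac\eps{24},
\]
a contradiction. A maximal family in $\mathcal L(\omega)$ with differences outside $S_*$ therefore has fewer than $k$ members, and the translates of $S_*$ by these members cover $\mathcal L(\omega)$. Finally, $k\le e^{\alpha m/2}$ because $m\ge C\ell$, so $\mathcal L(\omega)$ is $\alpha$-thin. \qed

\end{document}
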